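\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\usepackage[margin=0.9in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\RR}{\mathcal R}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\dz}{\partial_z}
\newcommand{\db}{\partial_{\bar z}}
\newcommand{\pO}{{\partial\Omega}}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\diag}{diag}
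\DeclareMathOperator{\re}{Re}

\title[P\'olya's inequality for the $\overline\partial$-Robin Laplacian]
{P\'olya's inequality for the $\overline\partial$-Robin Laplacian and quantum dot Dirac operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\subset\R^2$ be a bounded simply connected $\mathcal C^2$ domain. We prove that the eigenvalues of the Laplacian with boundary condition $2\bar\nu\db u+au=0$ satisfy
\[
\frac{4\pi k}{|\Omega|+|\pO|/a}<\mu_k(a)<\frac{4\pi(k-1)+a|\pO|}{|\Omega|}
\qquad\text{for all } a>0 \text{ and } k\geq1.
\]
We also show that the left-hand side is the leading term of $\mu_k(a)$ as $k\to+\infty$. Thus the analogue of P\'olya's conjecture holds for every $\overline\partial$-Robin Laplacian in $\Omega$. The non-strict form of the Dirichlet inequality of Tang and Wang is the limit $a\to+\infty$. We deduce a Weyl law for quantum dot Dirac operators with an explicit remainder, valid at every energy. For the massless operator with infinite mass boundary conditions, the number of eigenvalues in $(0,\lambda]$ differs from $|\Omega|\lambda^2/4\pi$ by less than $|\pO|\lambda/4\pi$.
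\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the distribution of the eigenvalues $0<\mu_1(a)\leq\mu_2(a)\leq\cdots$ of
\begin{equation}\label{eq:problem}
\begin{cases}
-\Delta u=\mu u&\text{in }\Omega,\\
2\bar\nu\db u+au=0&\text{on }\pO.
\end{cases}
\end{equation}
Here $\Omega\subset\R^2\equiv\C$ is a bounded $\mathcal C^2$ domain, $\nu$ is its outer unit normal regarded as a complex number, and $a>0$. The operator behind \eqref{eq:problem} is the \emph{$\overline\partial$-Robin Laplacian} $\RR_a$, studied by Duran \cite{Duran} following ideas of Antunes, Benguria, Lotoreichik, and Ourmi\`eres-Bonafos \cite{ABLO}.

To explain our question, recall that $\mu_k(a)$ increases to the $k$-th Dirichlet eigenvalue $\Lambda_k$ as $a\to+\infty$ \cite[Theorem 1.3]{Duran}. Weyl's law states that $\Lambda_k\sim4\pi k/|\Omega|$ as $k\to+\infty$, and P\'olya conjectured that the asymptotic value is always a lower bound:
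\begin{equation}\label{eq:Polya}
\Lambda_k\geq\frac{4\pi k}{|\Omega|}\quad\text{for all }k\geq 1.
\end{equation}
He proved this for tiling domains \cite{Polya}. Filonov, Levitin, Polterovich, and Sher proved it for the disk \cite{FLPS}. Recently, Tang and Wang obtained it, with strict inequality, for all bounded simply connected domains \cite{TW}, together with its Neumann counterpart in the Lipschitz case \cite{TWN}. We ask what the Weyl law for \eqref{eq:problem} is, and whether it also bounds every eigenvalue from below. There are two reasons to do so.

\begin{enumerate}[label=$(\roman*)$]
\item The boundary condition in \eqref{eq:problem} is not elliptic. As we shall see, the boundary contributes to the leading term of the Weyl law. An inequality with the Weyl constant must therefore count interior states and boundary states together, with no loss in either, and it contains \eqref{eq:Polya} as a limiting case.
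\item The numbers $\mu_k(a)$ determine the energy levels of quantum dot Dirac operators \cite{DMS}. Much is known about the first level. There are bounds in terms of the area \cite{BFSV2} and of other geometric quantities \cite{ABLO,DuranBounds,DMSPW}. Moreover, Ammari and Qiu \cite{AQ} have proved the Faber--Krahn inequality for infinite mass boundary conditions in smooth simply connected domains. Higher levels have been explored numerically \cite{ABK}. To our knowledge, no bound with the Weyl constant valid for all $k$ was available for them.
\end{enumerate}

\subsection{Notation}

We write $\N=\{1,2,\dots\}$, and $\D$ for the unit disk. The area and the perimeter of $\Omega$ are $|\Omega|$ and $|\pO|$. We set $\dz=\frac12(\partial_1-i\partial_2)$, $\db=\frac12(\partial_1+i\partial_2)$, and $\tau=i\nu$, so that
\begin{equation}\label{eq:Green}
\partial_\tau=i\nu\dz-i\bar\nu\db,\qquad
\int_\Omega2\dz f=\int_\pO\bar\nu f,\qquad
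\int_\Omega2\db f=\int_\pO\nu f.
\end{equation}
The Hermitian product $\langle\cdot,\cdot\rangle$ of $\C^n$ is linear in the first entry. The norms of $L^2(\Omega)$ and $L^2(\pO)$, for scalar or vector valued functions, are $\|\cdot\|_\Omega$ and $\|\cdot\|_\pO$. Eigenvalues are always repeated according to multiplicity.

We use the following facts from \cite[Theorems 1.1--1.3 and Lemma 3.1]{Duran}. The operator $\RR_a=-\Delta$ with domain
\[
\Dom(\RR_a)=\{u\in H^1(\Omega):\ \db u\in H^1(\Omega),\ 2\bar\nu\db u+au=0\text{ on }\pO\}
\]
is self-adjoint and has compact resolvent. Its eigenvalues are continuous in $a$, and
\begin{equation}\label{eq:minmax}
\mu_k(a)=\inf_{\dim F=k}\ \sup_{u\in F\setminus\{0\}}\frac{B_a(u)}{\|u\|_\Omega^2},
\qquad B_a(u):=\|2\db u\|_\Omega^2+a\|u\|_\pO^2.
\end{equation}
Since $\mathcal C^\infty(\overline\Omega)$ is dense in the form domain, $F$ may range over the complex subspaces of either $\mathcal C^\infty(\overline\Omega)$ or $H^1(\Omega)$. We write $\mu_{k,\Omega}(a)$ when the domain varies.

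\subsection{Boundary states in a disk}

Let $D_R$ be the disk of radius $R$ centered at the origin. The monomials $z^j$, $j\geq0$, are orthogonal in $L^2(D_R)$ and in $L^2(\partial D_R)$, and their Rayleigh quotients in \eqref{eq:minmax} are $2(j+1)a/R$. Hence
\begin{equation}\label{eq:disk}
\mu_{k,D_R}(a)\leq\frac{2ka}{R}=\frac{4\pi k}{|\partial D_R|/a}.
\end{equation}
So holomorphic functions produce about $\mu|\partial D_R|/(4\pi a)$ eigenvalues below a large energy $\mu$. These functions concentrate on the boundary, and they should hardly interact with the roughly $\mu|D_R|/(4\pi)$ states that live in the interior. This suggests that, for $\RR_a$, the role of the area is played by $|\Omega|+|\pO|/a$.

\subsection{Main results}

In all the statements below, $\Omega\subset\R^2$ is a bounded simply connected domain with $\mathcal C^2$ boundary. Our main theorem is proved in Sections \ref{sec:analytic} and \ref{sec:limit}.

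\begin{theorem}\label{thm:main}
For every $a>0$ and every $k\in\N$,
\begin{equation}\label{eq:main}
\frac{4\pi k}{|\Omega|+|\pO|/a}<\mu_k(a)<\frac{4\pi(k-1)+a|\pO|}{|\Omega|}.
\end{equation}
\end{theorem}

The next result, proved in Section \ref{sec:Weyl}, shows that the lower bound is exactly P\'olya's inequality for $\RR_a$.

\begin{theorem}\label{thm:Weyl}
For every $a>0$,
\[
\lim_{k\to+\infty}\frac{\mu_k(a)}{k}=\frac{4\pi}{|\Omega|+|\pO|/a}.
\]
\end{theorem}

\begin{remark}
By Theorem \ref{thm:Weyl}, the constant in the lower bound is optimal for each fixed $\Omega$ and $a$. It is also optimal for each fixed $k$. Indeed, by \eqref{eq:disk}, in $D_R$ the ratio between $\mu_k(a)$ and its lower bound is at most $1+aR/2$, which tends to $1$ as $a\to0^+$. For $k=1$ the upper bound is sharp in the same limit. At the other end of the family, the inequality $\mu_k(a)<\Lambda_k$ and the limit $a\to+\infty$ in \eqref{eq:main} give a new proof of \eqref{eq:Polya} for our domains.
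\end{remark}

\subsection{Consequences for quantum dot Dirac operators}

Let $m\geq0$, $\theta\in(-\frac\pi2,\frac\pi2)$, and $\vartheta:=(1-\sin\theta)/\cos\theta>0$. The energy levels of a quantum dot are the eigenvalues of
\begin{equation}\label{eq:Dirac}
\begin{cases}
-2i\dz v=(\lambda-m)u&\text{in }\Omega,\\
-2i\db u=(\lambda+m)v&\text{in }\Omega,\\
v=i\vartheta\nu u&\text{on }\pO,
\end{cases}
\end{equation}
with $u,v\in H^1(\Omega)$. The corresponding operator is self-adjoint and has discrete spectrum \cite{BFSV1}. The infinite mass boundary condition is $\theta=0$. We denote the nonnegative eigenvalues by $\lambda_1\leq\lambda_2\leq\cdots$, and we set $N(\lambda):=\#\{k:\lambda_k\leq\lambda\}$. The following two results are proved in Section \ref{sec:Dirac}.

\begin{theorem}\label{thm:Dirac}
For every $m\geq0$, $\theta\in(-\frac\pi2,\frac\pi2)$, and $\lambda>m$,
\begin{equation}\label{eq:DiracCount}
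-\vartheta(\lambda+m)\frac{|\pO|}{4\pi}
<N(\lambda)-\frac{|\Omega|}{4\pi}(\lambda^2-m^2)
<\frac{\lambda-m}{\vartheta}\,\frac{|\pO|}{4\pi}.
\end{equation}
In particular, for $m=0$ and infinite mass boundary conditions,
\begin{equation}\label{eq:neutrino}
\Big|N(\lambda)-\frac{|\Omega|}{4\pi}\lambda^2\Big|<\frac{|\pO|}{4\pi}\lambda\qquad\text{for all }\lambda>0.
\end{equation}
\end{theorem}

The case $m=\theta=0$ is the neutrino billiard of Berry and Mondragon \cite{BM}. Estimate \eqref{eq:neutrino} has no threshold in $\lambda$ and no dependence on the curvature of $\pO$. It fails if the right-hand side is multiplied by a factor smaller than $1/\sqrt2$, because in $\D$ one has $N(\lambda)=0$ for $\lambda<\sqrt2$ by the bound $\lambda_1^2|\Omega|\geq2\pi$ of \cite{BFSV2}. The closest result for all indices that we know is Martynyuk's lower bound for the Dirac eigenvalues of arbitrary metrics on the sphere \cite{Martynyuk}. It involves only the area and is optimal in that class, but for the squared eigenvalues it gives half of the Weyl value.

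Theorem \ref{thm:Dirac} also bears on the shape optimization problems of \cite{ABK}. Under a perimeter constraint, the disk minimizes every eigenvalue up to an error independent of $k$.

\begin{corollary}\label{cor:shape}
Let $m=\theta=0$ and $|\pO|=2\pi$. For every $k\in\N$ we have $\lambda_k(\Omega)>\lambda_k(\D)-2$. Moreover, if $\lambda_k(\Omega)\leq\lambda_k(\D)$, then $|\Omega|>\pi\big(1-2/\lambda_k(\D)\big)^2$.
\end{corollary}

Since $\lambda_k(\D)\sim2\sqrt k$, the domains that do at least as well as the disk have isoperimetric deficit $O(k^{-1/2})$. This is a Dirac analogue of a theorem of Bucur and Freitas \cite{BF}.

\subsection{Strategy and organization of the paper}

We owe a key idea to Tang and Wang \cite{TW}. They transport sequences along $\pO$ by a differential equation built from the unilateral shift, and they observe that the rank one self-commutator of the shift produces the area with the Weyl constant. They then detect Dirichlet eigenvalues as crossings of the eigenphases of the monodromy while the domain grows.

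We use a finite dimensional version of this structure inside $\Omega$, and we do not follow any crossings. An integral identity of Bochner--Kodaira type reduces both inequalities in \eqref{eq:main} to counting solutions of matrix Cauchy--Riemann equations under a spectral boundary condition. The count is a winding number. This is in the spirit of Aharonov and Casher \cite{AC} and of Atiyah, Patodi, and Singer \cite{APS}. A scalar argument of this kind was used in \cite{FFGKP} to produce negative eigenvalues of Pauli operators.

Section \ref{sec:circle} contains two lemmas on the circle. In Section \ref{sec:analytic} we prove \eqref{eq:main} in analytic domains, up to an error that vanishes as the size of the matrices grows. In Section \ref{sec:limit} we pass to the limit and obtain the strict inequalities. Sections \ref{sec:Weyl} and \ref{sec:Dirac} deal with the Weyl law and with Dirac operators.

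\begin{remark}
Simple connectedness is essential to our argument, because it identifies the traces of holomorphic functions in $\Omega$ with a Hardy space on one circle. We prove nothing for domains with holes, where, as far as we know, even \eqref{eq:Polya} is open in general.
\end{remark}

\section{Preliminary results on the circle}\label{sec:circle}

Fix $n\in\N$. Let $\HH$ be the space of smooth $2\pi$-periodic functions $f(t)=\sum_{j\in\Z}f_je^{ijt}$ with values in $\C^n$, and set
\[
\HH_+:=\{f\in\HH:\ f_j=0\text{ for }j<0\},\qquad
\HH_-:=\{f\in\HH:\ f_j=0\text{ for }j\geq0\}.
\]
Then $\HH_+$ and $e^{it}\HH_-$ consist of the boundary values of the holomorphic and of the antiholomorphic functions in $\mathcal C^\infty(\overline\D,\C^n)$, respectively.

\subsection{An index formula}

By a \emph{loop} we mean a smooth $2\pi$-periodic map $g$ into the invertible $n\times n$ matrices. We denote by $\wind g$ the winding number of $\det g$ around the origin. Birkhoff's factorization theorem \cite[Theorem 8.1.2]{PS} states that every loop can be written as
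\[
g_-\Lambda g_+,\qquad\Lambda(t)=\diag(e^{ip_1t},\dots,e^{ip_nt}),\quad p_j\in\Z.
\]
Here $g_+$ and $g_-$ are loops that extend holomorphically, with invertible values, to $\D$ and to the exterior of $\D$ in the Riemann sphere, respectively. We need the following classical consequence.

\begin{lemma}\label{lem:index}
For any two loops $g$ and $h$,
\[
\codim(g\HH_++h\HH_-)-\dim(g\HH_+\cap h\HH_-)=\wind g-\wind h.
\]
The codimension is taken in $\HH$, and both terms on the left are finite.
\end{lemma}

\begin{proof}
Factorize $h^{-1}g=g_-\Lambda g_+$. We have $g_\pm\HH_\pm=\HH_\pm$ and $\wind g_\pm=0$, so $\wind g-\wind h=\sum_jp_j$. Multiplication by $(hg_-)^{-1}$ is an automorphism of $\HH$ that maps the pair $(g\HH_+,h\HH_-)$ to $(\Lambda\HH_+,\HH_-)$. In the $j$-th coordinate, the last two spaces consist of the functions with frequencies $\geq p_j$ and $\leq-1$, respectively. This coordinate contributes $\max\{p_j,0\}$ to the codimension and $\max\{-p_j,0\}$ to the dimension.
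\end{proof}

\subsection{Periodic first order systems}

Let $V$ be a smooth $2\pi$-periodic function with values in the Hermitian $n\times n$ matrices. Consider the real valued quadratic form
\[
b_V(f):=\int_0^{2\pi}\langle-if'-Vf,f\rangle\,dt,\qquad f\in\HH.
\]
The solution of $W'=iVW$, $W(0)=I$, is unitary. We call $U:=W(2\pi)$ the \emph{monodromy} of $V$, and we write
\begin{equation}\label{eq:K}
U=e^{-2\pi iK},\quad\text{with $K$ Hermitian and with eigenvalues in }[0,1).
\end{equation}

\begin{lemma}\label{lem:Floquet}
There is a loop $Y$ such that
\begin{enumerate}[label=$(\roman*)$]
\item $b_V\geq0$ on $Y\HH_+$, and $b_V<0$ on $Y\HH_-\setminus\{0\}$;
\item $\wind Y=\frac1{2\pi}\int_0^{2\pi}\tr V\,dt+\tr K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $Y(t):=W(t)e^{itK}$. This matrix is unitary, and it is periodic because $W(t+2\pi)=W(t)U$. For $f\in\HH$ we have $-i(Yf)'-VYf=Y(-if'+Kf)$. Hence
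\[
b_V(Yf)=2\pi\sum_{j\in\Z}\langle(j+K)f_j,f_j\rangle.
\]
The matrix $j+K$ is nonnegative for $j\geq0$ and negative definite for $j\leq-1$, which gives $(i)$. Item $(ii)$ follows from $\det Y(t)=\exp\big(i\int_0^t\tr V+it\tr K\big)$.
\end{proof}

\section{Eigenvalue bounds in analytic domains}\label{sec:analytic}

In this section we assume that $\Omega=\phi(\D)$, where $\phi$ is holomorphic and injective in a neighborhood of $\overline\D$. We identify functions on $\pO$ with periodic functions through $\gamma(t):=\phi(e^{it})$. Then $\HH_+$ and $e^{it}\HH_-$ are the traces of the holomorphic and of the antiholomorphic functions in $\mathcal C^\infty(\overline\Omega,\C^n)$. We also fix $R>0$ such that $\Omega\subset D_R$.

\subsection{Two matrix Cauchy--Riemann operators}

Let $\mu>0$, $\beta\in\R$, and $n\geq2$. Set
\[
\varepsilon:=\frac{\mu}{4n},\qquad c_j:=\sqrt{\mu(1-j/n)}\quad\text{for }1\leq j\leq n-1.
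\]
Let $P$ be the orthogonal projection of $\C^n$ onto the first basis vector $e_1$, and let $T$ be the weighted shift
\[
T(w_1,\dots,w_n):=(c_1w_2,\dots,c_{n-1}w_n,0).
\]
Since $TT^*=\diag(c_1^2,\dots,c_{n-1}^2,0)$ and $T^*T=\diag(0,c_1^2,\dots,c_{n-1}^2)$, we have
\begin{equation}\label{eq:comm}
TT^*-T^*T+4\varepsilon I=\mu P.
\end{equation}
With $A(z):=T+\varepsilon zI$, we define, for $w\in\mathcal C^\infty(\overline\Omega,\C^n)$,
\[
\LL w:=2\db w+Aw,\qquad\MM w:=2\dz w-A^*w.
\]
The first row of $T^*$ vanishes, so
\begin{equation}\label{eq:first}
(\MM w)_1=2\dz w_1-\varepsilon\bar zw_1.
\end{equation}

Both operators have explicit integrating factors. The matrices
\[
G(z):=e^{-\varepsilon|z|^2/2}e^{-\bar zT/2},\qquad\widetilde G(z):=e^{\varepsilon|z|^2/2}e^{zT^*/2}
\]
satisfy
\begin{equation}\label{eq:factors}
\LL(Gf)=2G\db f,\qquad\MM(\widetilde Gf)=2\widetilde G\dz f.
\end{equation}
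Their determinants are positive because $\tr T=0$. Thus, as loops, $\wind G=\wind\widetilde G=0$.

Finally, we apply Lemma \ref{lem:Floquet} to
\begin{equation}\label{eq:V}
V(t):=\tfrac12|\gamma'(t)|\,\big(\bar\nu A+\nu A^*+\beta P\big)(\gamma(t)),
\end{equation}
and we keep the notation $U$, $K$, $Y$. Since $\tr A=\mu z/4$ and $\int_\pO\bar\nu z=2|\Omega|$, we obtain
\begin{equation}\label{eq:flux}
\wind Y=\Phi+\tr K,\qquad\text{where}\quad\Phi:=\frac{\mu|\Omega|+\beta|\pO|}{4\pi}.
\end{equation}
The following identity links the form $b_V$ with the operators $\LL$ and $\MM$.

\begin{lemma}\label{lem:identity}
For every $w\in\mathcal C^\infty(\overline\Omega,\C^n)$,
\begin{equation}\label{eq:identity}
\|\MM w\|_\Omega^2=\|\LL w\|_\Omega^2+\mu\|w_1\|_\Omega^2+\beta\|w_1\|_\pO^2+2b_V(w).
\end{equation}
\end{lemma}

\begin{proof}
Expanding the squares,
\begin{align*}
|\MM w|^2-|\LL w|^2={}&4|\dz w|^2-4|\db w|^2+\langle(AA^*-A^*A)w,w\rangle\\
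&-4\re\big(\langle A\dz w,w\rangle+\langle Aw,\db w\rangle\big).
\end{align*}
The last parenthesis equals $\dz\langle Aw,w\rangle-\varepsilon|w|^2$, and $AA^*-A^*A=TT^*-T^*T$. By \eqref{eq:comm},
\[
|\MM w|^2-|\LL w|^2=\mu|w_1|^2+4|\dz w|^2-4|\db w|^2-4\re\dz\langle Aw,w\rangle.
\]
We integrate over $\Omega$. By \eqref{eq:Green},
\[
4\int_\Omega\big(|\dz w|^2-|\db w|^2\big)=2\int_\pO\langle\nu\dz w-\bar\nu\db w,w\rangle=2\int_\pO\langle-i\partial_\tau w,w\rangle
\]
and
\[
4\re\int_\Omega\dz\langle Aw,w\rangle=\int_\pO\langle(\bar\nu A+\nu A^*)w,w\rangle.
\]
By \eqref{eq:V}, the difference of these two quantities is $2b_V(w)+\beta\|w_1\|^2_\pO$.
\end{proof}

The term $\varepsilon z$, which amounts to a weak constant magnetic field, is what makes \eqref{eq:comm} possible in finite dimension. It leads to the perturbed form
\[
B_{a,\varepsilon}(u):=\|2\db u+\varepsilon zu\|_\Omega^2+a\|u\|_\pO^2.
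\]
By the triangle inequality,
\begin{equation}\label{eq:perturb}
\big|B_{a,\varepsilon}(u)^{1/2}-B_a(u)^{1/2}\big|\leq\varepsilon R\|u\|_\Omega.
\end{equation}

\subsection{The lower bound}

Here we solve $\MM w=ue_1$ with $b_V(w)\geq0$. The winding number counts the linear conditions that this imposes on $u$.

\begin{proposition}\label{prop:lower}
Let $a>0$, $k\in\N$, and $\beta=\mu/a$. If $\Phi-\tr(I-K)<k$, then
\[
\sqrt{\mu_k(a)}\geq\sqrt\mu-\varepsilon R.
\]
\end{proposition}

\begin{proof}
Set $\mathcal N:=e^{it}\widetilde G\HH_-$. By \eqref{eq:factors}, this is the space of traces of the solutions $w\in\mathcal C^\infty(\overline\Omega,\C^n)$ of $\MM w=0$.

\underline{Step 1.} We show that $Y\HH_++\mathcal N$ has codimension less than $k$. Suppose that $\MM w=0$ and that the trace of $w$ lies in $Y\HH_+$. All the terms on the right of \eqref{eq:identity} are then nonnegative, so $w_1=0$ and $\LL w=0$. The latter equation gives $c_jw_{j+1}=-(2\db+\varepsilon z)w_j$ for $1\leq j\leq n-1$, and hence $w=0$. Thus $Y\HH_+\cap\mathcal N=\{0\}$. Since $\wind(e^{it}\widetilde G)=n$, Lemma \ref{lem:index} and \eqref{eq:flux} yield
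\[
\codim(Y\HH_++\mathcal N)=\Phi+\tr K-n=\Phi-\tr(I-K)<k.
\]

\underline{Step 2.} Let $F\subset\mathcal C^\infty(\overline\Omega)$ have dimension $k$. We find $u\in F\setminus\{0\}$ and $w\in\mathcal C^\infty(\overline\Omega,\C^n)$ such that
\begin{equation}\label{eq:solve}
\MM w=ue_1\quad\text{and}\quad b_V(w)\geq0.
\end{equation}
For every $u\in F$, the equation $2\dz f=u\widetilde G^{-1}e_1$ has a solution $f\in\mathcal C^\infty(\overline\Omega,\C^n)$: extend the right-hand side to a smooth compactly supported function and convolve with $1/(2\pi\bar z)$. By \eqref{eq:factors}, $w^u:=\widetilde Gf$ solves $\MM w^u=ue_1$. Making these choices on a basis of $F$, we may assume that $u\mapsto w^u$ is linear. By Step 1, there is $u\neq0$ for which the trace of $w^u$ belongs to $Y\HH_++\mathcal N$. Subtracting from $w^u$ a solution of the homogeneous equation, we get a solution $w$ whose trace lies in $Y\HH_+$. It satisfies \eqref{eq:solve}.

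\underline{Step 3.} From \eqref{eq:solve} and \eqref{eq:identity} we obtain
\begin{equation}\label{eq:dual}
\|w_1\|_\Omega^2+\frac1a\|w_1\|_\pO^2\leq\frac1\mu\|u\|_\Omega^2.
\end{equation}
On the other hand, $u=2\dz w_1-\varepsilon\bar zw_1$ by \eqref{eq:first}. Integration by parts, the Cauchy--Schwarz inequality, and \eqref{eq:dual} give
\[
\|u\|_\Omega^2=-\int_\Omega w_1\,\overline{(2\db u+\varepsilon zu)}+\int_\pO\bar\nu w_1\bar u
\leq\mu^{-1/2}\|u\|_\Omega\,B_{a,\varepsilon}(u)^{1/2}.
\]
By \eqref{eq:perturb}, $B_a(u)^{1/2}\geq(\sqrt\mu-\varepsilon R)\|u\|_\Omega$. Since $F$ was arbitrary, the result follows from \eqref{eq:minmax}.
\end{proof}

\subsection{The upper bound}

Now we use the solutions of $\LL w=0$ with $b_V(w)<0$ to build test functions.

\begin{proposition}\label{prop:upper}
Let $a>0$, $k\in\N$, and $\beta=-a$. If $\Phi+\tr K>k-1$, then
\[
\sqrt{\mu_k(a)}\leq\sqrt\mu+\varepsilon R.
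\]
\end{proposition}

\begin{proof}
By \eqref{eq:flux}, the integer $\wind Y$ is at least $k$. Lemma \ref{lem:index} gives
\[
\dim(G\HH_+\cap Y\HH_-)\geq\wind Y-\wind G\geq k.
\]
In view of \eqref{eq:factors}, there is a $k$-dimensional space $Z\subset\mathcal C^\infty(\overline\Omega,\C^n)$ of solutions of $\LL w=0$ whose traces lie in $Y\HH_-$, and on which the trace map is injective. For $w\in Z\setminus\{0\}$, set $u:=\overline{w_1}$. By \eqref{eq:first}, $2\db u+\varepsilon zu$ is the conjugate of $(\MM w)_1$. Therefore \eqref{eq:identity} yields
\[
B_{a,\varepsilon}(u)\leq\|\MM w\|_\Omega^2+a\|w_1\|_\pO^2=\mu\|u\|_\Omega^2+2b_V(w)<\mu\|u\|_\Omega^2.
\]
In particular $u\neq0$, so $\{\overline{w_1}:w\in Z\}$ has dimension $k$. We conclude by \eqref{eq:perturb} and \eqref{eq:minmax}.
\end{proof}

Both $\tr K$ and $\tr(I-K)$ are nonnegative. Letting $n\to+\infty$ in the two propositions therefore already gives \eqref{eq:main} in analytic domains, with non-strict inequalities.

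\section{General domains and strict inequalities}\label{sec:limit}

We return to a bounded simply connected $\mathcal C^2$ domain $\Omega$. A Riemann map $\phi:\D\to\Omega$ extends to a $\mathcal C^1$ diffeomorphism of the closures \cite[Theorem 3.5]{Pommerenke}. For $r\in(0,1)$, the results of Section \ref{sec:analytic} apply to $\Omega_r:=\phi(r\D)$, parametrized by $\zeta\mapsto\phi(r\zeta)$.

The conformal map $z\mapsto\phi(r\phi^{-1}(z))$ from $\Omega$ onto $\Omega_r$ has derivative tending to $1$ uniformly in $\overline\Omega$ as $r\to1^-$. Composition with it identifies $H^1(\Omega_r)$ with $H^1(\Omega)$ and preserves $\int|\db u|^2$. It changes the other two integrals in \eqref{eq:minmax} by factors that tend to $1$ uniformly in $u$. Consequently,
\begin{equation}\label{eq:approx}
\mu_{k,\Omega_r}(a)\to\mu_{k,\Omega}(a),\quad|\Omega_r|\to|\Omega|,\quad|\partial\Omega_r|\to|\pO|\qquad\text{as }r\to1^-.
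\end{equation}
To obtain strict inequalities we must keep $\tr K$ and $\tr(I-K)$ away from zero in the limit.

\subsection{The limiting monodromy}

Let $S(y_1,y_2,\dots):=(y_2,y_3,\dots)$ be the shift on $\ell^2(\N)$, and let $P$ again be the projection onto $e_1$. With $\kappa:=\sqrt\mu$, consider along $\pO$ the equation
\begin{equation}\label{eq:ODE}
\partial_\tau y=\tfrac i2\big(\kappa\bar\nu S+\kappa\nu S^*+\beta P\big)y.
\end{equation}
Let $U_\infty$ be the operator that sends the initial value at $\phi(1)$ to the value after one turn. For $\beta=0$ this is, up to conventions, the transport of \cite{TW}, where a counterpart of the next lemma appears.

\begin{lemma}\label{lem:nontrivial}
If $a,\mu>0$ and $\beta\in\{\mu/a,-a\}$, then $U_\infty\neq I$.
\end{lemma}

\begin{proof}
Write $\mathcal B\psi:=2\bar\nu\db\psi+a\psi$ on $\pO$. For $|\omega|=1$, consider the plane wave $\psi_\omega(z):=\exp\big(\frac\kappa2(\omega z-\bar\omega\bar z)\big)$. It satisfies
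\[
\mathcal B\psi_\omega=(a-\kappa\bar\nu\bar\omega)\psi_\omega,\qquad
\partial_\tau\psi_\omega=\tfrac{i\kappa}2(\nu\omega+\bar\nu\bar\omega)\psi_\omega,\qquad
\overline{\psi_\omega}=\psi_{-\omega}.
\]
Let $X$ be the space of all $g\in L^2(\pO)$ such that $\int_\pO g\,\mathcal B\psi_\omega=0$ whenever $|\omega|=1$.

\underline{Step 1.} We show that $X$ has finite dimension. For $g\in X$, the distribution $\Theta_g:\psi\mapsto\int_\pO g\,\mathcal B\psi$ belongs to $H^{-2}(\R^2)$ and is supported in $\pO$. Its Fourier transform is entire and vanishes on the real circle $|\xi|=\kappa$. Hence it vanishes on the connected nonsingular complex curve $\xi_1^2+\xi_2^2=\mu$, and its quotient by $\mu-\xi_1^2-\xi_2^2$ is entire. By \cite[Theorem 7.3.2]{Hormander}, this is exactly the condition for $\Theta_g=(\Delta+\mu)f$ to hold with a compactly supported distribution $f$.

Since $\Theta_g\in H^{-2}(\R^2)$, we have $f\in L^2(\R^2)$. Moreover, $f$ is real analytic in the connected set $\R^2\setminus\overline\Omega$, so it vanishes there. Thus
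\begin{equation}\label{eq:weak}
\int_\Omega f\,(\Delta+\mu)\psi=\int_\pO g\,\mathcal B\psi\qquad\text{for all }\psi\in\mathcal C^\infty(\overline\Omega).
\end{equation}
By a partition of unity, translation, and mollification, $\mathcal C^\infty(\overline\Omega)$ is dense in $\{\psi\in H^1(\Omega):\db\psi\in H^1(\Omega)\}$ with its natural norm. So \eqref{eq:weak} extends to this space. Taking $\psi\in\Dom(\RR_a)$ and using self-adjointness, we find $\bar f\in\ker(\RR_a-\mu)$, which has finite dimension.

It remains to see that the linear map $g\mapsto f$ is injective. If $f=0$, take $\psi=\rho\chi$, with $\rho$ a $\mathcal C^2$ defining function of $\Omega$ and $\chi$ smooth. Then $\int_\pO g\chi\,\partial_\nu\rho=0$ for all $\chi$, and hence $g=0$.

\underline{Step 2.} Suppose that $U_\infty=I$. Let $y$ solve \eqref{eq:ODE} with initial value in $\ell^1(\N)$. Then $y$ is a single-valued $\mathcal C^1$ function from $\pO$ to $\ell^1(\N)$. For $|\omega|=1$, the function $\hat y:=\sum_{j\geq1}y_j\omega^{j-1}$ satisfies
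\[
\partial_\tau\hat y=\tfrac{i\kappa}2(\nu\omega+\bar\nu\bar\omega)\hat y+\tfrac i2(\beta-\kappa\bar\nu\bar\omega)y_1.
\]
Integrating $\partial_\tau(\psi_{-\omega}\hat y)$ over $\pO$, we get
\begin{equation}\label{eq:moments}
\int_\pO y_1(\beta-\kappa\bar\nu\bar\omega)\psi_{-\omega}=0.
\end{equation}
If $\beta=-a$, this says that $y_1\in X$. If $\beta=\kappa^2/a$, we conjugate \eqref{eq:moments} and use
\[
\frac{\kappa^2}a-\kappa\nu\omega=-\frac{\kappa\nu\omega}{a}(a-\kappa\bar\nu\bar\omega)
\]
to find that $\nu\overline{y_1}\in X$. Finally, if $y_1\equiv0$, the components of \eqref{eq:ODE} give successively $y_2\equiv0$, $y_3\equiv0$, and so on. In both cases we have an injective real-linear map from $\ell^1(\N)$ into $X$. This contradicts Step 1.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $a>0$ and $k\in\N$. For the lower bound, we take $\beta=\mu/a$ and let $\mu_\star$ be the left-hand side of \eqref{eq:main}. For the upper bound, we take $\beta=-a$ and let $\mu_\star$ be the right-hand side. In either case, let $V$, $U$, $K$, and $\Phi$ be the objects of Section \ref{sec:analytic} for the domain $\Omega_r$ and the parameters $\mu$, $\beta$, $n$. Explicitly,
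\[
V(t)=\tfrac12\big(\bar qA+qA^*+\beta|q|P\big),\qquad q=re^{it}\phi'(re^{it}),\quad A=T+\varepsilon\phi(re^{it})I.
\]

Regard $\C^n$ as a subspace of $\ell^2(\N)$, and extend $V(t)$ by zero and $U$ by the identity. As $(n,r,\mu)\to(+\infty,1,\mu_\star)$, the operators $V(t)$ stay uniformly bounded. They converge strongly to the coefficient of \eqref{eq:ODE} at $\mu_\star$, written in the variable $t$ and without the factor $i$. By dominated convergence in the Picard series, $U\to U_\infty$ strongly.

By Lemma \ref{lem:nontrivial}, there is $\delta>0$ such that $\|U-I\|>2\pi\delta$ whenever $n$ is large, $r$ is close to $1$, and $\mu$ is close to $\mu_\star$. Since $|e^{-2\pi is}-1|\leq2\pi\operatorname{dist}(s,\Z)$, it follows from \eqref{eq:K} that $K$ has an eigenvalue in $(\delta,1-\delta)$. For all such parameters,
\begin{equation}\label{eq:gap}
\tr K>\delta\quad\text{and}\quad\tr(I-K)>\delta.
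\end{equation}

For the lower bound, note that $\Phi\to k$ as $(r,\mu)\to(1,\mu_\star)$. Fix $\mu>\mu_\star$ so close to $\mu_\star$ that \eqref{eq:gap} and $\Phi<k+\delta$ hold for all large $n$ and all $r$ close to $1$. Proposition \ref{prop:lower} gives
\[
\sqrt{\mu_{k,\Omega_r}(a)}\geq\sqrt\mu-\frac{\mu R}{4n}.
\]
Letting $n\to+\infty$ and using \eqref{eq:approx}, we obtain $\mu_k(a)\geq\mu>\mu_\star$.

For the upper bound, $\Phi\to k-1$. Fix $\mu\in(0,\mu_\star)$ so close to $\mu_\star$ that \eqref{eq:gap} and $\Phi>k-1-\delta$ hold for all large $n$ and all $r$ close to $1$. Proposition \ref{prop:upper} and the same limits give $\mu_k(a)\leq\mu<\mu_\star$.
\end{proof}

\section{The Weyl law for $\RR_a$}\label{sec:Weyl}

We first construct the boundary states that replace the monomials of the disk.

\begin{lemma}\label{lem:edge}
There is $C>0$, depending only on $\Omega$, with the following property. For every $s>0$ and $\delta\in(0,1)$ there is a space of holomorphic functions in $H^1(\Omega)$, of dimension at least $(1-\delta)s|\pO|/(2\pi)$, on which
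\[
\|h\|_\pO^2\leq2(s+C)\|h\|_\Omega^2.
\]
\end{lemma}

\begin{proof}
Choose a smooth real periodic function $V$ such that $V(t)\leq s|\phi'(e^{it})|$ and $\int_0^{2\pi}V\geq(1-\delta)s|\pO|$. By Lemmas \ref{lem:index} and \ref{lem:Floquet} with $n=1$, the space $\HH_+\cap Y\HH_-$ has the required dimension, and $b_V\leq0$ on it. Given $f$ in this space, extend it holomorphically to $\D$ and set $h:=f\circ\phi^{-1}\in\mathcal C^1(\overline\Omega)$. By conformal invariance,
\[
2\|\dz h\|_\Omega^2=2\pi\sum_{j\geq0}j|f_j|^2\leq\int_0^{2\pi}V|f|^2\,dt\leq s\|h\|_\pO^2.
\]
Let $E$ be a $\mathcal C^1$ vector field on $\overline\Omega$ with $|E|\leq1$ and $E=\nu$ on $\pO$, and set $C:=\max|\operatorname{div}E|$. Since $|\nabla|h|^2|=2|h||\dz h|$, the divergence theorem gives
\begin{align*}
\|h\|_\pO^2&\leq C\|h\|_\Omega^2+2\|h\|_\Omega\|\dz h\|_\Omega\\
&\leq(s+C)\|h\|_\Omega^2+\frac1s\|\dz h\|_\Omega^2\leq(s+C)\|h\|_\Omega^2+\frac12\|h\|_\pO^2.\qedhere
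\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Weyl}]
Set $N_a(\mu):=\#\{k:\mu_k(a)\leq\mu\}$ and $\alpha:=(|\Omega|+|\pO|/a)/(4\pi)$. By Theorem \ref{thm:main}, $N_a(\mu)\leq\alpha\mu$. It suffices to prove that $\liminf_{\mu\to+\infty}N_a(\mu)/\mu\geq\alpha$.

Fix $\delta\in(0,1)$, and then $r<1$ with $|\Omega_r|\geq(1-\delta)|\Omega|$. By Montel's theorem, restriction is a compact operator from the Bergman space of $\Omega$ to $L^2(\Omega_r)$. Hence $\|h\|_{\Omega_r}\leq\delta\|h\|_\Omega$ on a subspace of the Bergman space of finite codimension $\ell$. For large $\mu$, intersect this subspace with the space given by Lemma \ref{lem:edge} for $s=\mu/(2a)-C$. We obtain a space $F_1$ on which $a\|h\|_\pO^2\leq\mu\|h\|_\Omega^2$, with
\[
\dim F_1\geq(1-\delta)\frac{|\pO|}{2\pi}\Big(\frac\mu{2a}-C\Big)-\ell.
\]
Let $F_2$ be spanned by the Dirichlet eigenfunctions of $\Omega_r$ with eigenvalue at most $\mu$, extended by zero. By the classical Weyl law, $\dim F_2=|\Omega_r|\mu/(4\pi)+o(\mu)$.

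For $h\in F_1$ and $\varphi\in F_2$ we have $|\int_\Omega h\bar\varphi|\leq\delta\|h\|_\Omega\|\varphi\|_\Omega$. So $\|h+\varphi\|_\Omega^2\geq(1-\delta)(\|h\|_\Omega^2+\|\varphi\|_\Omega^2)$, and the sum $F_1+F_2$ is direct. Since $h$ is holomorphic and $\varphi\in H^1_0(\Omega)$,
\[
B_a(h+\varphi)=\|\nabla\varphi\|_\Omega^2+a\|h\|_\pO^2\leq\frac\mu{1-\delta}\|h+\varphi\|_\Omega^2.
\]
By \eqref{eq:minmax}, $N_a\big(\mu/(1-\delta)\big)\geq\dim F_1+\dim F_2\geq(1-\delta)\alpha\mu-o(\mu)$. We let $\mu\to+\infty$ and then $\delta\to0^+$.
\end{proof}

\section{Eigenvalues of quantum dot Dirac operators}\label{sec:Dirac}

The correspondence between \eqref{eq:problem} and \eqref{eq:Dirac} is due to \cite{DMS}; see also \cite{ABLO} for $m=\theta=0$. We need to know that it respects the ordering of all the eigenvalues.

\begin{lemma}\label{lem:dictionary}
For every $k\in\N$ we have $\lambda_k>m$ and $\mu_k\big(\vartheta(\lambda_k+m)\big)=\lambda_k^2-m^2$.
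\end{lemma}

\begin{proof}
Let $(u,v)$ solve \eqref{eq:Dirac}. Multiplying the first equation by $\bar u$ and integrating by parts,
\[
(\lambda-m)\|u\|_\Omega^2=(\lambda+m)\|v\|_\Omega^2+\vartheta\|u\|_\pO^2.
\]
If $0\leq\lambda\leq m$, all three terms vanish. Then $u$ and $\bar v$ are holomorphic with zero trace, so $u=v=0$. Thus $\lambda_1>m$.

For $\lambda>m$, set $a(\lambda):=\vartheta(\lambda+m)$. Substituting $v=-2i\db u/(\lambda+m)$ shows that $(u,v)\mapsto u$ is an isomorphism from the solutions of \eqref{eq:Dirac} onto $\ker\big(\RR_{a(\lambda)}-(\lambda^2-m^2)\big)$. Hence the multiplicity of $\lambda$ is the number of indices $j$ such that
\begin{equation}\label{eq:root}
\frac{\mu_j(a(\lambda))}{a(\lambda)}=\frac{\lambda-m}\vartheta.
\end{equation}
The left-hand side is positive and continuous in $\lambda\in(m,+\infty)$, and it is nonincreasing by \eqref{eq:minmax}. The right-hand side increases strictly from $0$ to $+\infty$. So \eqref{eq:root} has exactly one root for each $j$, and these roots are nondecreasing in $j$. They list the nonnegative eigenvalues with multiplicity, so the $k$-th root is $\lambda_k$.
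\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Dirac}]
Define
\[
Q_+(\lambda):=(\lambda^2-m^2)|\Omega|+\frac{\lambda-m}\vartheta|\pO|,\qquad
Q_-(\lambda):=(\lambda+m)\big((\lambda-m)|\Omega|-\vartheta|\pO|\big).
\]
By Lemma \ref{lem:dictionary} and Theorem \ref{thm:main} with $a=\vartheta(\lambda_k+m)$,
\begin{equation}\label{eq:Q}
Q_+(\lambda_k)>4\pi k\quad\text{and}\quad Q_-(\lambda_k)<4\pi(k-1)\qquad\text{for all }k\in\N.
\end{equation}
Let $\lambda>m$ and $j:=N(\lambda)$. The function $Q_+$ is positive and increasing in $(m,+\infty)$, and $\lambda_j\leq\lambda$ if $j\geq1$. Hence $Q_+(\lambda)>4\pi j$. If $Q_-(\lambda)<0$, then clearly $Q_-(\lambda)<4\pi j$. Otherwise $Q_-$ is increasing in $[\lambda,+\infty)$, and $Q_-(\lambda)\leq Q_-(\lambda_{j+1})<4\pi j$. This proves \eqref{eq:DiracCount}, and \eqref{eq:neutrino} is the case $m=0$, $\vartheta=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:shape}]
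The isoperimetric inequality gives $|\Omega|\leq\pi$. Applying the first inequality in \eqref{eq:Q} to $\Omega$ and the second one to $\D$, we get
\[
\lambda_k(\Omega)>\sqrt{4k+1}-1\quad\text{and}\quad\lambda_k(\D)<\sqrt{4k-3}+1.
\]
This proves the first claim. If $\lambda_k(\Omega)\leq\lambda:=\lambda_k(\D)$, then \eqref{eq:Q} also gives
\[
\lambda^2|\Omega|+2\pi\lambda>4\pi k>\pi\lambda^2-2\pi\lambda+4\pi.
\]
Therefore $\lambda^2|\Omega|>\pi(\lambda-2)^2$, which is the second claim.
\end{proof}

\end{document}
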